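\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Soliton resolution for the FPUT lattice]{On soliton resolution for the\\ Fermi--Pasta--Ulam--Tsingou lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sixty years ago, Zabusky and Kruskal proposed that the motion of the Fermi--Pasta--Ulam--Tsingou chain is organized by solitary waves. This picture has been confirmed for the integrable continuum limits of the chain, the Boussinesq and KdV equations. For a non-integrable chain, it has been known only for solutions that start near solitary waves. We prove soliton resolution outside the sound cone for every interaction potential with a nonzero cubic term. Every solution of small energy converges there, in the energy norm, to a sum of solitary waves; no decay, long-wave, or genericity assumption is made. More generally, we resolve the leading edge of every solution whose amplitude stays small and whose energy is finite on a right half-line. The total energy may be infinite. For the shock problem, it follows that a weak shock which stays small emits an infinite train of solitary waves.
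\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1955, Fermi, Pasta, and Ulam reported on computations, carried out with Tsingou, for a chain of equal masses coupled by anharmonic springs \cite{FPU}. If $p_n$ is the velocity of the $n$th mass and $r_n$ is the compression of the spring to its right, then the FPUT lattice is
\begin{equation}\label{fput}
\dot r_n=p_n-p_{n+1},\qquad \dot p_n=V'(r_{n-1})-V'(r_n),\qquad n\in\Z.
\end{equation}
Long waves of small amplitude are formally governed by the Boussinesq equation
\begin{equation}\label{bous}
u_{tt}=u_{xx}+(u^2)_{xx}+u_{xxxx},
\end{equation}
see \cite{Zak}, and each direction of propagation is governed by the Korteweg--de Vries (KdV) equation. Zabusky and Kruskal discovered solitons while studying \eqref{fput} through the second of these limits \cite{ZK}.

The long-time behavior of \eqref{bous} was determined by Charlier and Lenells \cite{CL}, who also established soliton resolution, away from some transition zones, for generic Schwartz data without unstable modes \cite{CL2}. Their results rest on integrability, which the physical systems behind \eqref{bous} do not have. Here we ask whether the resolution into solitary waves holds for the lattice itself. We show that it does, throughout the region outside the sound cone.

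\subsection{Background}
For decaying data, the emergence of solitons was proved by inverse scattering in \cite{ES} for KdV and in \cite{KT} for the Toda lattice, which is the integrable case of \eqref{fput}. A recent result for the Benjamin--Ono equation is \cite{GGM}. Resolution theorems without integrability are known mainly for energy-critical wave equations, see e.g. \cite{DKM}.

Solitary waves of \eqref{fput} were constructed in \cite{FW}. Friesecke and Pego \cite{FP} showed that the small ones are close to KdV solitons and are asymptotically stable under exponentially localized perturbations. Mizumachi extended this to the energy space \cite{M09} and to well-separated sums of solitary waves \cite{M13}, and counter-propagating pairs were treated in \cite{HW}. All these stability theorems assume that the solution starts near the configuration to which it converges. The KdV approximation is valid for general long waves \cite{SW,HKY,HJ}, but for a given solution it applies only on a bounded time interval.

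Solutions of infinite energy arise in the shock problem, where one half of the chain runs into the other. Simulations show an oscillatory front that keeps widening \cite{HS}. For KdV this behavior was described in \cite{GP}, and Khruslov \cite{Kh} proved that the leading edge splits into infinitely many solitons. The Toda shock problem was solved in \cite{VDO}. We know of no corresponding theorem for a non-integrable lattice.

\subsection{The lack of conservation laws}
Apart from the linear quantities $\sum r_n$ and $\sum p_n$, a general lattice has only its energy to work with. In particular, no conserved functional is known for which the solitary waves are constrained minimizers. Moreover, smallness does not make the problem perturbative. A solitary wave of amplitude $\eps^2$ has energy of order $\eps^3$, and $\eps$ is not bounded below in advance. Measured in the units of such a wave, the rest of the solution may have arbitrarily large amplitude and energy. Our argument therefore works at the leading edge of the solution and uses no bound on the energy behind it.

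\subsection{Description of main results}
We prove three theorems.
\begin{enumerate}[$-$]
\item Theorem \ref{mainth} resolves the leading edge into solitary waves for every solution of uniformly small amplitude whose energy is finite on a right half-line.
\item Theorem \ref{energyth} is unconditional. It gives soliton resolution on both sides of the sound cone for all initial data that are small in $\ell^2$.
\item Theorem \ref{shockth} shows that a weak shock either grows to a fixed size or emits infinitely many solitary waves.
\end{enumerate}

\subsection{Comparison to the Boussinesq equation}
Outside the sound cone, solutions of \eqref{bous} contain solitons, breathers, and a radiative wave of order $t^{-1/2}$ \cite{CL,CL2}. Our results show that only the solitons have a counterpart in the lattice. We make no statement inside the cone. There, resolution into solitary waves and a decaying remainder is false in general, because some of the potentials we allow have standing breathers of arbitrarily small amplitude \cite{J}. We also leave open whether the Painlev\'e II front of \cite{CL} occurs in the lattice.

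\subsection{Organization of the paper}
Section \ref{mainsec} contains the statements. The proof removes solitary waves one at a time, starting from the right, and has three ingredients. In Section \ref{lawsec}, we show that no large wave can stay just behind a quiet region. This gives KdV limits at the leading edge. In Section \ref{kdvsec}, we show that such a limit develops an isolated leading soliton, even if it is unbounded on the left. In Section \ref{repsec}, we show that whatever follows a solitary wave pushes it forward. These facts are combined in Section \ref{proofsec}. The shock problem is treated in Section \ref{shocksec}, and Appendix \ref{app} derives the estimates we need on solitary waves.

Several tools are borrowed. Weighted energy estimates and the strategy of compactness and rigidity come from \cite{Kato,MM}, and the former were brought to the lattice in \cite{M09}. The test function arguments are of the type used in \cite{MP}. The comparison of KdV solitons with kinks through the Miura map follows \cite{MV,BK}. Repulsion between two nearly equal solitons was studied in \cite{M03}. The only stability result we use is the linear estimate of Pego and Weinstein \cite{PW}.

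\subsection{Notation}
\begin{enumerate}[$-$]
\item $C$ denotes a positive constant whose value may change from line to line.
\item Integers are called \emph{sites} and points of $\Z+\frac12$ are called \emph{bonds}. The indicator function of the bonds is $\one$.
\item $\chi_a(X)=(1+e^{-aX})^{-1}$.
\item $Q(X)=\frac12\sech^2(X/2)$ and $Q_\kappa(X)=2\kappa^2\sech^2(\kappa X)$.
\end{enumerate}

\section{Main results}\label{mainsec}

\begin{assumption}[The potential]
$V$ is smooth near $0$, with $V(0)=V'(0)=0$, $V''(0)>0$, and $V'''(0)\neq0$.
\end{assumption}

This assumption is in force throughout. It covers the original $\alpha$-chain and the Lennard-Jones and Morse potentials. By rescaling time and amplitude, we arrange that $V''(0)=1$ and $V'''(0)=\frac12$. The speed of sound is then $1$.

We regard a solution as a single function $u(x,t)$ of $x\in\frac12\Z$, with $u(n)=p_n$ and $u(n+\frac12)=r_n$. Put $F=u$, $e=u^2$ at the sites and $F=V'(u)$, $e=2V(u)$ at the bonds. Then \eqref{fput} becomes
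\begin{equation}\label{stag}
\dot u(x)=F(x-\tfrac12)-F(x+\tfrac12),
\end{equation}
and the energy is $\frac12\sum_xe(x)$.

\subsection{Solitary waves}
We label the solitary waves of \cite{FP} by their rate of decay $\eps$. Their speed is $c(\eps)=\frac2\eps\sinh\frac\eps2$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}[Solitary waves]\label{wavelemma}
For small $\eps>0$ there are even functions $\varphi^0_\eps,\varphi^1_\eps$, of class $C^1$ in $\eps$, with the following properties. Let $U_\eps(x;\xi)=\eps^2\varphi^i_\eps(\eps(x-\xi))$, where $i=0$ at the sites and $i=1$ at the bonds. Then $U_\eps(x;c(\eps)t)$ solves \eqref{stag}. As $\eps\to0$,
\[
\sup_X\Big(e^{|X|}\big(|\varphi^i_\eps-Q|+|\partial_X(\varphi^i_\eps-Q)|\big)+e^{\frac9{10}|X|}|\eps\partial_\eps\varphi^i_\eps|\Big)\to0.
\]
\end{lemma}

\subsection{Soliton resolution}
\begin{assumption}[The solution]\label{solass}
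$u$ solves \eqref{stag} for $t\ge0$, $|u(x,t)|\le\delta$ for all $x$ and $t$, and $\sum_{x>0}u(x,0)^2<\infty$.
\end{assumption}

\begin{theorem}[Resolution of the leading edge]\label{mainth}
There is a $\delta>0$, depending only on $V$, such that the following holds under Assumption \ref{solass}. There exist a possibly empty, possibly infinite sequence $\eps_1\ge\eps_2\ge\dots>0$ and $C^1$ functions $\xi_j(t)$ such that, as $t\to\infty$:
\begin{enumerate}[$(i)$]
\item $\dot\xi_j\to c_j:=c(\eps_j)$ and $\xi_j-\xi_{j+1}\to\infty$.
\item For each index $M$ and each $r>0$,
\[
\sum_{x>\xi_M(t)-r}\Big|u(x,t)-\sum_{j\le M}U_{\eps_j}(x;\xi_j(t))\Big|^2\to0.
\]
\item If $\sigma>1$ is not one of the $c_j$ and is exceeded by only finitely many of them, then
\begin{equation}\label{resolution}
\sum_{x>\sigma t}\Big|u(x,t)-\sum_{c_j>\sigma}U_{\eps_j}(x;\xi_j(t))\Big|^2\to0.
\end{equation}
\end{enumerate}
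\end{theorem}

Sections \ref{lawsec}--\ref{proofsec} contain the proof.

\subsection{Solutions of small energy}
If $u(\cdot,0)$ is small in $\ell^2$, conservation of energy shows that the solution is global and satisfies Assumption \ref{solass}. By $(ii)$, the energies of the solitary waves are then summable, so $c_j\to1$ if the sequence is infinite. This gives our second theorem.

\begin{theorem}[Soliton resolution for small energy]\label{energyth}
There is a $\delta_0>0$ such that every solution with $\|u(\cdot,0)\|_{\ell^2}\le\delta_0$ is global and satisfies the conclusions of Theorem \ref{mainth}. In particular, \eqref{resolution} holds, with a finite sum, for every $\sigma>1$ that is not one of the $c_j$.
\end{theorem}

The symmetry $(r_n,p_n)\mapsto(r_{-n-1},-p_{-n})$ gives the same result for $x<-\sigma t$.

\subsection{The shock problem}
\begin{theorem}[Weak shocks]\label{shockth}
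There is a $C>0$ with the following property. Let $p_->0$, and let $u$ be the solution with $r_n(0)=0$ for all $n$, $p_n(0)=p_-$ for $n<0$, and $p_n(0)=0$ for $n\ge0$. Then either $|u|$ exceeds $\delta$ at some point, or the sequence in Theorem \ref{mainth} is infinite and $c_j\ge1+p_-/C$ for all $j$.
\end{theorem}

The proof is in Section \ref{shocksec}. The threshold $\delta$ does not depend on $p_-$. We do not know whether the first alternative occurs for small $p_-$.

\section{Local conservation laws}\label{lawsec}

From now on $u$ satisfies Assumption \ref{solass} with $\delta$ small.

\subsection{Frames}
A \emph{frame} of scale $\eps$ with origin $(x_0,t_0)$ is the change of variables
\[
X=\eps(x-t-x_0),\qquad T=\eps^3(t-t_0)/24,\qquad q=\eps^{-2}u.
\]
Except in Section \ref{shocksec}, $\eps$ is small. In a frame, $F=F(q)$ and $e=e(q)$ stand for $\eps^{-2}F$ and $\eps^{-4}e$, and $\int$ stands for $\frac\eps2\sum_x$. Thus $\int e$ is the energy divided by $\eps^3$. Let
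\[
\nabla g=\frac{g(X+\frac\eps2)-g(X)}{\eps/2},\qquad Dg=\frac{g(X+\frac\eps2)-g(X-\frac\eps2)}{\eps},\qquad Kg=\frac{24}{\eps^2}(Dg-g').
\]
By Taylor's formula, $Kg$ is an average of $g'''$ over $[X-\frac\eps2,X+\frac\eps2]$. We also have $F=(1+O(\delta))q$, $e=(1+O(\delta))q^2$, and
\[
N:=24\eps^{-2}(F-q)=(6+O(\delta))q^2\one,\qquad 24\eps^{-2}(F^2-e)=O(|q|^3)\one.
\]
Summation by parts in \eqref{stag} gives, for a weight $g(X,T)$,
\begin{align}
\frac d{dT}\int gq&=\int(g_T+Kg)q+\int(Dg)N,\label{mass}\\
\frac d{dT}\int ge&=\int\Big(g_Te+(Kg)F^2-3(\nabla g)(\nabla F)^2+24\eps^{-2}g'(F^2-e)\Big).\label{energy}
\end{align}
For \eqref{energy}, write the flux $FF^+$ between neighboring points as $\frac12(F^2+(F^+)^2)-\frac12(F^+-F)^2$. By truncation and Gronwall's inequality, the energy in $x>r$ is finite and tends to zero as $r\to\infty$, locally uniformly in $t$. Hence \eqref{energy} also holds for $g=\chi_a$.

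\subsection{Energy estimates}
A \emph{cell} is an interval of length one. Let $m$, $m^b$, and $d$ be the integrals of $e$, $e\one$, and $(\nabla F)^2$ over a cell. On the cell, $F^2\le Cm^{1/2}(m+d)^{1/2}$. Therefore, for every $\nu>0$,
\begin{equation}\label{cell}
\int_{\rm cell}|q|^3\one\le Cm^bm^{1/4}(m+d)^{1/4}\le\nu(m+d)+C_\nu m^bm^{2/3}.
\end{equation}
Let $0<a\le1$ and $\chi=\chi_a(X-l(T))$, and let $m_j$ be the energy in $[l+j,l+j+1)$. Since $|\chi'''|\le a^2\chi'$, \eqref{energy} and \eqref{cell} give
\begin{equation}\label{mono}
\frac d{dT}\int\chi e+\int\chi'(\nabla F)^2\le(2a^2-\dot l)\int\chi'e+C_a\sum_je^{-a|j|}m_j^{5/3}.
\end{equation}
We have $e^{-a|j|}m_j\le C\int\chi e$. So, if $\dot l\ge0$,
\begin{equation}\label{third}
\frac d{dT}\int\chi e\le C_a\Big(1+\int\chi e\Big)^{2/3}\int e^{-a|X-l|/3}\,e.
\end{equation}

\subsection{Bounds behind a quiet region}
The next lemma rests on the positivity of the flux $N$. A large wave would push mass into the region ahead of it.

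\begin{lemma}\label{shadow}
If $\int_{X>0}e\le A$ for $|T|\le4\tau$, then $\int\chi_ae\le C(a,\tau,A)$ for $|T|\le\tau$ and $0<a\le1$.
\end{lemma}

\begin{proof}
Let $\rho=q-\eps^2e$ and $g=\zeta(T)^2\sech(\frac a3(X-2))$, where $\zeta\in C_c^\infty(-4\tau,4\tau)$ equals $1$ on $[-2\tau,2\tau]$. Subtract $\eps^2$ times \eqref{energy} from \eqref{mass}. Since $\eps^2|q|\le\delta$,
\begin{equation}\label{rho}
\frac d{dT}\int g\rho\ge\int\Big((Dg)N+12(\nabla g)(F^+-F)^2-C\delta|g'|e-C(|g_T|+|Kg|)|q|\Big).
\end{equation}
For $X\le1$ we have $g'\ge g/C_a$. There the first term controls $g'F^2$ at the bonds, and the second term transfers this control to the sites. Together they absorb the third term. For $X>0$, each of the first three terms is controlled by the hypothesis. Now integrate in $T$ and apply the Cauchy--Schwarz inequality to the last term. We obtain
\[
\int_{-2\tau}^{2\tau}\int e^{-a|X|/3}\,e\,dT\le C.
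\]
In particular, $\int\chi_ae\le C$ at some time in $[-2\tau,-\tau]$. The lemma follows from \eqref{third}.
\end{proof}

\begin{lemma}[KdV limits]\label{limit}
Consider a sequence of solutions and frames with $\delta_n,\eps_n\to0$. Suppose that, for each $a\in(0,1]$, $\int\chi_ae_n$ stays bounded on bounded intervals of $T$ as $n\to\infty$. Extend $q_n$ as a step function of $X$. Then a subsequence converges in $L^2_{loc}(\R^2)$, and weakly in $L^2_{loc}(\R)$ for each $T$, to a weakly continuous solution $q\in L^2_{loc}(\R;H^1_{loc})$ of
\begin{equation}\label{kdv}
q_T+6qq_X+q_{XXX}=0.
\end{equation}
On bounded time intervals, the integrals of $e_n$ against exponentially decaying weights converge to those of $q^2$.
\end{lemma}

\begin{proof}
By \eqref{mono}, $\nabla F_n$ is bounded in $L^2_{loc}(\R^2)$. Also $F_n-q_n=O(\delta_n)q_n$. By \eqref{mass}, the functions $\int gq_n$ with $g\in C_c^\infty(\R)$ are locally equi-Lipschitz in $T$. These facts give the compactness. The bound on $\nabla F_n$ also shows that sites and bonds have the same limit, so $N_n\to3q^2$ weakly. Hence \eqref{mass} tends to \eqref{kdv}. For the last claim, control the tails by using a smaller $a$.
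\end{proof}

\section{The leading edge of a KdV solution}\label{kdvsec}

In this section the variables of \eqref{kdv} are called $x$ and $t$. Let $\theta>0$ be a small absolute constant and let $L\ge1$. We denote by $\mathcal K$ the set of solutions on $\R^2$ that have the regularity in Lemma \ref{limit} and satisfy
\begin{equation}\label{class}
\int_{x>L(1+|t|)}q^2dx\le64\theta,\qquad \int e^{-a|x|}q^2dx\ \text{ is locally bounded in $t$ for each $a>0$}.
\end{equation}
Such solutions need not be bounded as $x\to-\infty$, so inverse scattering is not available. We use the Lax pair directly.

\subsection{Lax pair}
\begin{lemma}\label{lax}
Let $q\in\mathcal K$ and $\kappa\ge1$. There is a function $\psi$, with $\psi$ and $\psi_x$ continuous in $(x,t,\kappa)$, such that
\begin{equation}\label{laxpair}
\psi_{xx}=(\kappa^2-q)\psi,\qquad\psi_t=q_x\psi-(2q+4\kappa^2)\psi_x.
\end{equation}
On $x\ge L(1+|t|)$, $\psi$ is positive and $y:=\kappa+\psi_x/\psi$ has $H^1$ norm $O(\theta^{1/2})$. Wherever $\psi>0$,
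\begin{equation}\label{miura}
q=2\kappa y-y^2-y_x,\qquad(\log\psi)_t=4\kappa^3-y_{xx}-6\kappa y^2+2y^3.
\end{equation}
\end{lemma}

\begin{proof}
Work on a bounded time interval and choose $x_0\ge L(1+|t|)$ on it. The equation
\[
y(x)=\int_x^\infty e^{-2\kappa(s-x)}(q+y^2)(s)\,ds
\]
is a contraction in a small ball of $H^1(x_0,\infty)$. Its solution determines a decaying solution $\psi$ of the first equation in \eqref{laxpair}, up to a factor depending on $t$. We fix this factor by requiring that the second identity in \eqref{miura} hold after integration against a given bump function supported in $(x_0,\infty)$.

Apply the same construction to a mollification $q^\nu$ of $q$ in $t$. This function solves KdV with the forcing term $\partial_xf^\nu$, where $f^\nu=3(q^\nu)^2-3(q^2)^\nu$ tends to zero in $L^1$ on right half-strips. Let $Z^\nu$ be the difference of the two sides of the second equation in \eqref{laxpair}. A computation gives
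\begin{equation}\label{Zeq}
(\partial_x^2+q^\nu-\kappa^2)Z^\nu=-\psi^\nu\partial_xf^\nu.
\end{equation}
Dropping the superscripts, we find on $x>x_0$ that
\[
(Z/\psi)_x=-f-\psi^{-2}\int_x^\infty(\psi^2)_xf+C(t)\psi^{-2}.
\]
The left side equals $y_t+y_{xxx}+(6\kappa y^2-2y^3)_x$, which lies in $H^{-2}$. Since $\psi^{-2}$ grows exponentially, $C(t)=0$. By the normalization, $Z^\nu\to0$ in $L^1_{loc}$ for $x>x_0$, and then for all $x$ by \eqref{Zeq}. Since $\psi^\nu$ and $\psi^\nu_x$ converge locally uniformly, \eqref{laxpair} follows, and \eqref{miura} is a restatement of it.
\end{proof}

By Sturm's theory, $\psi(\cdot,t)$ has a zero if and only if
\begin{equation}\label{sturm}
\int\big(f_x^2+(\kappa^2-q)f^2\big)dx<0\quad\text{for some }f\in C_c^\infty(\R).
\end{equation}
Let $\kappa_*(q)$ be the supremum of those $\kappa\ge1$ for which this happens at some time. If there is no such $\kappa$, let $\kappa_*(q)=1$. For $\kappa\ge\kappa_*(q)$, $\psi$ is positive everywhere. Squaring the first identity in \eqref{miura} and integrating against the fourth power of a cutoff, we then obtain
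\begin{equation}\label{ybound}
\int_I(y_x^2+y^4)\le C_\kappa\Big(1+\int_{2I}q^2\Big)
\end{equation}
for each cell $I$ and its double $2I$. The second identity gives, for moving translates $g$ of $\chi_a$,
\begin{equation}\label{gardner}
\frac d{dt}\int gy^2=\int(g_t+g_{xxx})y^2+\int g_x(8\kappa y^3-3y_x^2-3y^4).
\end{equation}

The goal of this section is the following result. Its constants may depend on $L$.

\begin{proposition}[The leading soliton]\label{kdvprop}
Let $q\in\mathcal K$ and suppose that $\kappa=\kappa_*(q)>1$. Then $\kappa\le\kappa_{\max}(L)$. Moreover, there are times $t_i\to\infty$, which may be chosen in any set of full measure, and points $x_i$ such that
\[
q(\cdot+x_i,t_i)\to Q_\kappa\ \text{ in }L^2_{loc},\qquad x_i-2\kappa^2t_i\to\infty.
\]
For each $r\ge0$, the lines $l_i(t)=x_i+r-2\kappa^2(t_i-t)$ satisfy
\begin{equation}\label{swept}
\limsup_{i\to\infty}\int_0^{t_i}\!\!\int e^{-|x-l_i(t)|/12}q^2\,dx\,dt\le Ce^{-r/12}.
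\end{equation}
\end{proposition}

\subsection{Persistence of zeros}
\begin{lemma}\label{zeros}
If $\psi(\cdot,t_0)$ has a zero, then so does $\psi(\cdot,t)$ for every $t\ge t_0$. If $z(t)$ is the largest zero, then $I(t)=\int_{z(t)}^\infty\psi^2dx$ is nonincreasing.
\end{lemma}

\begin{proof}
Zeros are simple. Hence $z$ is continuous, and it can only cease to exist by tending to $-\infty$. While it exists,
\begin{equation}\label{zdot}
\dot z=2q(z,t)+4\kappa^2,\qquad\frac d{dt}\log I=-4A,\qquad\partial_\kappa z=-\frac{2\kappa}A,\qquad A:=\frac{\psi_x(z,t)^2}I.
\end{equation}
To obtain the first formula, apply the chain rule in \eqref{laxpair} to smooth approximations of the indicator of $\{\psi>0\}$. One can pass to the limit because $q$ is locally in $L^2_tC_x$. The second formula then follows from $(\psi^2)_t=(2q\psi^2+4\psi_x^2-8\kappa^2\psi^2)_x$. The third follows from $(\psi\psi_{\kappa x}-\psi_x\psi_\kappa)_x=2\kappa\psi^2$.

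Fix $t_1>t_0$ and let $I_R=[-2R,-R]$. We claim that
\begin{equation}\label{growth}
\int_{t_0}^{t_1}\!\!\int_{I_R}q^2\le CR^2\quad\text{for large }R.
\end{equation}
Test \eqref{kdv} against $g=R\zeta(t/R)^2\beta(x/R)$. Here $\zeta\in C_c^\infty(-1,1)$ equals $1$ near $0$, and $\beta$ has compact support and equals $(x+3)_+^6$ for $x\le3L$. This gives $3\iint g_xq^2=-\iint(g_t+g_{xxx})q$. By \eqref{class}, the region $x>3LR$ contributes $O(R^{3/2})$. Elsewhere $(g_t+g_{xxx})^2\le Cg_x$, and \eqref{growth} follows from the Cauchy--Schwarz inequality.

Let $S$ be the set of $\kappa$ in a given compact interval for which $z$ exists at $t_0$ and escapes before $t_1$. Each such zero crosses $I_R$ from right to left. Integrating \eqref{zdot} over the pairs $(\kappa,t)$ with $\kappa\in S$ and $z\in I_R$, up to the time of escape, we get for large $R$
\[
\tfrac12R|S|\le2\iint|q(z)|\le C\Big(\iint q(z)^2|\partial_\kappa z|\Big)^{1/2}\Big(\iint A\Big)^{1/2}.
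\]
At fixed $t$ the map $\kappa\mapsto z$ is injective, so the first factor is $O(R)$ by \eqref{growth}. Since $I$ is bounded below on $[t_0,t_1]$, \eqref{zdot} shows that $A$ is integrable over all pairs $(\kappa,t)$ before escape. The second factor therefore tends to zero as $R\to\infty$. Thus $|S|=0$. Condition \eqref{sturm} is open and monotone in $\kappa$, so the zero persists for every $\kappa$.
\end{proof}

Let $\beta\ge0$ be a bump function of integral one supported in $(0,1)$. If $\psi>0$ to the right of a line $l(t)$ of slope $v$, then \eqref{miura} gives
\begin{equation}\label{loggrowth}
\frac d{dt}\int\beta(x-l)\log\psi=\kappa(4\kappa^2-v)+\int\beta(x-l)\big(vy-y_{xx}-6\kappa y^2+2y^3\big).
\end{equation}
If $\psi$ also has a zero, then $\int\beta(x-l)\log\psi$ is bounded above as $t\to\infty$, by Lemma \ref{zeros} and Jensen's inequality. Taking $l=L(1+t)$, we get $\kappa(4\kappa^2-L)\le C(\kappa+L)$. This proves that $\kappa_*(q)\le\kappa_{\max}(L)$.

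\subsection{The speed of the front}
From now on $\kappa=\kappa_*(q)>1$. Let $\psi',y'$ correspond to some $\kappa'\in[1,\kappa)$. The difference $h=y'-y$ solves
\[
h(x)=\int_x^\infty e^{-2\kappa'(s-x)}\big(2(\kappa-\kappa')y+2yh+h^2\big)ds.
\]
Fix $\alpha_0>0$ small, depending only on $L$. If $\int_{x_0}^\infty y^2\le2\alpha_0$, a contraction argument shows that
\begin{equation}\label{compare}
\psi'>0\quad\text{and}\quad|h(x)|\le C\int_x^\infty e^{-(s-x)}|y|\,ds\qquad\text{for }x\ge x_0.
\end{equation}
By Lemma \ref{zeros}, it follows that $\int_\R y^2>2\alpha_0$ for all $t$ beyond some $t_0\ge0$. For such $t$ and $0<\alpha\le\alpha_0$, we define the front $\Xi_\alpha(t)$ by
\[
\int\chi_{2\kappa}(x-\Xi_\alpha)y^2=\alpha,
\]
and we write $\Xi=\Xi_{\alpha_0}$. Note that $\int_{\Xi_\alpha}^\infty y^2\le2\alpha$ and $\Xi_\alpha-\Xi\ge\frac1{2\kappa}\log\frac{\alpha_0}\alpha$. Let $f=\omega y$, where $\omega$ is any constant multiple of $\sech\kappa(x-\Xi_\alpha)$. By \eqref{gardner} and an integration by parts, $\Xi_\alpha$ is absolutely continuous and
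\begin{equation}\label{speed}
(\dot\Xi_\alpha-\kappa^2)\int f^2+3\int f_x^2+3\int y^2f^2=8\kappa\int yf^2
\end{equation}
for almost every $t$. In particular, $\dot\Xi_\alpha\le10\kappa^2$.

Next use \eqref{gardner} with $g=\chi_{1/12}(x-l(t))$, where $l$ is a line of slope at least $1$. To the right of $\Xi$, the cubic term is absorbed because $\alpha_0$ is small. To the left of $\Xi$, we use $8\kappa y^3-2y^4\le C$. This yields
\begin{equation}\label{sweep}
\int_{t_0}^{t_1}\!\!\int e^{-|x-l|/12}(y^2+y_x^2+y^4)\le C\int gy^2\Big|_{t=t_0}+C\int_{t_0}^{t_1}e^{-(l-\Xi)/12}dt.
\end{equation}

\begin{lemma}\label{lower}
$\limsup_{t\to\infty}\Xi(t)/t\ge4\kappa^2$.
\end{lemma}

\begin{proof}
Otherwise we can choose $v\ge1$ and $\kappa'\in[1,\kappa)$ with $\limsup\Xi/t<v<4\kappa'^2$. For $l=vt$, the right side of \eqref{sweep} is bounded as $t_1\to\infty$. Apply \eqref{loggrowth} to $\psi'$. By \eqref{compare} and \eqref{sweep}, its last term lies in $L^1(dt)+L^2(dt)$. Hence $\int\beta(x-l)\log\psi'\to\infty$. This is impossible, because $\psi'$ has a zero at all large times.
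\end{proof}

The next lemma shows that only a soliton can attain this speed.

\begin{lemma}\label{rigid}
Let $\alpha_i\to0$. Let $t_i$ be times at which \eqref{speed} holds for $\alpha=\alpha_i$, and suppose that $v_i=\dot\Xi_{\alpha_i}(t_i)$ satisfies $\liminf v_i\ge4\kappa^2$. Then $v_i\to4\kappa^2$, and $q(\cdot+x_i,t_i)\to Q_\kappa$ in $L^2_{loc}$ for some $x_i$ with $|x_i-\Xi(t_i)|\le C$.
\end{lemma}

\begin{proof}
Translate so that $\Xi(t_i)=0$, and normalize $\omega_i(0)=1$. Since $\Xi_{\alpha_i}\to\infty$, we have $\omega_i\to e^{\kappa x}$. Moreover, $\omega_i\le2e^{\kappa x}$ everywhere and $\omega_i\ge\frac12e^{\kappa x}$ for $x\le\Xi_{\alpha_i}$.

On $x>0$, the right side of \eqref{speed} is at most $C\alpha_0^{1/2}\|f_i\|_{H^1}^2$. On $x<0$, it is at most $C+2\int y_i^2f_i^2$. Hence $\|f_i\|_{H^1}$ and $\int\omega_i^2y_i^4$ are bounded. It follows that
\[
\int_r^\infty y_i^2\le Ce^{-2\kappa r}+2\alpha_i,\qquad\int_{-\infty}^{-r}\omega_i^2|y_i|^3\le Ce^{-\kappa r/2}.
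\]
Along a subsequence, $v_i\to v$ and $f_i$ converges weakly in $H^1$ to some $f=e^{\kappa x}y$. By the tail bounds, $\int y_if_i^2\to\int yf^2$ and $\int\chi_{2\kappa}y^2=\alpha_0$. Thus $y\ne0$, and
\[
(v-4\kappa^2)\int f^2+\int\big(3f_x^2+3\kappa^2f^2+3y^2f^2-8\kappa yf^2\big)\le0.
\]
Integration by parts shows that the second integral equals
\[
3\int e^{2\kappa x}(y_x+2\kappa y-y^2)^2.
\]
Hence $v=4\kappa^2$ and $y=\kappa(1-\tanh\kappa(x-x_0))$, where $x_0$ is determined by $\alpha_0$. Since equality holds, $f_i\to f$ strongly in $H^1$. The first identity in \eqref{miura} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{kdvprop}}
Let $\alpha_i\to0$. By Lemma \ref{rigid}, $\dot\Xi_{\alpha_i}\le4\kappa^2+o(1)$ almost everywhere, uniformly in $t$. By Lemma \ref{lower}, we can choose $s_i\to\infty$ so that $\Xi$ and $\Xi_{\alpha_i}$ both have mean speed at least $4\kappa^2-o(1)$ on $[t_0,s_i]$. Consequently, $\dot\Xi_{\alpha_i}\ge4\kappa^2-o(1)$ on a subset of $[t_0,s_i]$ whose relative measure tends to $1$.

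Consider also the times at which $\Xi(t)-3\kappa^2t$ equals its maximum over $[t_0,t]$. Since $\dot\Xi\le10\kappa^2$, these times have relative measure at least $1/8$ for large $i$. We choose $t_i\to\infty$ in both sets. Lemma \ref{rigid} gives the convergence to $Q_\kappa$, and
\[
l_i(t)-\Xi(t)\ge r-C+\kappa^2(t_i-t)\qquad\text{for }t_0\le t\le t_i.
\]
In particular, $l_i(t_0)\to\infty$, so the interval $[0,t_0]$ does not contribute to \eqref{swept}. On $[t_0,t_i]$ we use \eqref{sweep} and $q^2\le C(y^2+y_x^2+y^4)$. \qed

\section{Repulsion}\label{repsec}

We return to the lattice and study a solution which is near a solitary wave in some neighborhood of its crest.

\subsection{Modulation}
Fix a frame. For $|k-1|\le\frac1{100}$ and $Y\in\R$, let $Z=k(X-Y)$ and $U=k^2\varphi^i_{k\eps}(Z)$. This is a solution if $k$ is constant and $\dot Y$ equals
\[
s(k):=24\eps^{-2}(c(k\eps)-1)=k^2+O(\eps^2).
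\]
Its energy $H(k)=\int e(U)$ is independent of $Y$. As $\eps\to0$, it tends to $\frac23k^3$ in $C^1$. Put
\[
w=q-U,\quad G=F(q)-F(U),\quad\tilde e=e(q)-e(U)-2F(U)w,\quad\tilde N=24\eps^{-2}(G-F'(U)w).
\]
Up to relative errors $O(\delta+\eps^2)$, we have
\[
G=w,\qquad\tilde e=w^2,\qquad\tilde N=6w^2\one,\qquad24\eps^{-2}(F'(U)-1)=12U\one.
\]
Also, $24\eps^{-2}(G^2-\tilde e)=O((|U|+|w|)w^2)\one$.

Now let $k$ and $Y$ depend on $T$, and write $\mathfrak m=\dot k\,\partial_kU-(\dot Y-s)U'$ and $c=c(k\eps)$. At a fixed lattice point, the time derivative of $U$ is $-24\eps^{-2}cU'+\mathfrak m$. The computation that led to \eqref{mass} and \eqref{energy} now gives
\begin{align}
\frac d{dT}\int gw&=\int\Big((g_T+Kg)w+24\eps^{-2}(Dg)(G-w)-g\mathfrak m\Big),\label{relmass}\\
\frac d{dT}\int g\tilde e&=\int\Big(g_T\tilde e+(Kg)G^2-3(\nabla g)(\nabla G)^2+24\eps^{-2}g'(G^2-\tilde e)\Big)\notag\\
&\quad-2\int g\big(cU'\tilde N+F'(U)w\mathfrak m\big),\label{relenergy}\\
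\frac d{dT}\int F(U)w&=c\int U'\tilde N-\tfrac12H'(k)\dot k+\int F'(U)w\mathfrak m.\label{force}
\end{align}
Behind the crest, $U'\tilde N\ge0$ for every $w$. This is the repulsion.

Let $b=\frac{11}{10}$. For a large $R$ to be fixed, define $\Omega$ by $\Omega(-\infty)=0$ and
\[
\Omega'(Z)=\frac{e^{bZ}}{1+e^{(b+1)(Z-R)}}.
\]
Thus $\Omega'$ decays faster than $U$ on the left and at the same rate as $U$ on the right. We use the quantities
\begin{align*}
\mathcal P&=\int e^{-|Z|/10}w^2,&\Lambda&=\int e^{-b|Z|}w^2,&W&=\int e^{-|Z|}w^2\one,\\
J&=\int\Omega'(Z)\big(w^2+(\nabla G)^2\big),&\mathcal E&=\frac1{\Omega(\infty)}\int\Omega(Z)\tilde e.
\end{align*}
Fix an odd $\beta\in C_c^\infty(\R)$ with $\int\beta Q'\,dX\ne0$. As long as $\mathcal P$ is small, the implicit function theorem provides $C^1$ functions $k,Y$ such that
\begin{equation}\label{orth}
\int F(U)w=\int\beta(X-Y)w=0.
\end{equation}
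Finally, let $m_j$ be the integral of $w^2$ over $j\le Z<j+1$. For a small absolute constant $\theta_1$, let $\mathcal R$ be the sum of $\Omega'(j)m_j^{5/3}$ over those $j\ge0$ for which $m_j>\theta_1$.

\begin{proposition}[Repulsion]\label{repprop}
There are absolute constants $R,\theta_1,C_0$ such that the following holds for each $\eta>0$ and all sufficiently small $\gamma>0$. Suppose that $\delta,\eps\le\gamma$, and that \eqref{orth}, $|k-1|\le\frac1{100}$, and $\mathcal P\le\gamma$ hold on $[0,T_1]$. Put
\[
\mathcal D=\int_0^{T_1}(J+W)\,dT,\qquad\varrho=\mathcal P(0)+\int_0^{T_1}\mathcal R\,dT.
\]
Then
\begin{gather}
|\dot k|\le C(J+W),\qquad|\dot Y-s|^2\le C\Lambda\le C\min(J,\mathcal P),\label{modul}\\
\mathcal E(T_1)\le\mathcal E(0)+\eta\mathcal D+C\varrho,\label{junk}\\
\big[H(k)-C_0\mathcal E\big]_0^{T_1}\ge C^{-1}\mathcal D-C\varrho,\label{lyap}\\
\Big|\frac d{dT}\int\zeta(X-Y)\tilde e\Big|\le C_\zeta(J+W)\quad\text{for each }\zeta\in C_c^\infty(\R).\label{localvar}
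\end{gather}
The constants $C$ are absolute.
\end{proposition}

\subsection{Differential inequalities}
The last term of \eqref{force} is $O((|\dot k|+|\dot Y-s|)\Lambda^{1/2})$. Hence \eqref{orth}, \eqref{relmass}, and \eqref{force} give
\[
|\dot Y-s|\le C(\Lambda^{1/2}+|\dot k|),\qquad|\dot k|\le C(W+\Lambda).
\]
Since $W\le(\Lambda\mathcal P)^{1/2}$, we obtain \eqref{modul}, and also
\begin{equation}\label{ksmall}
|\dot k|\le C(\gamma\Lambda)^{1/2}.
\end{equation}
By Lemma \ref{wavelemma}, $U'\ge e^Z/C$ for $Z\le-1$. For $Z\ge-1$ we have $|U'|\le Ce^{-|Z|}\le C\Omega'$. So \eqref{force} gives
\begin{equation}\label{push}
\frac d{dT}H(k)\ge C^{-1}W-CJ.
\end{equation}
The constants so far are independent of $R$. The bound \eqref{localvar} follows from \eqref{relenergy}, \eqref{modul}, and \eqref{cell}. The latter also holds with $(w,G)$ in place of $(q,F)$.

We now estimate the terms of \eqref{relenergy} for $g=\Omega(Z)$. Let $\Lambda_0=\int_{|Z|\le R_0}w^2$, where $R_0\le R$ is a large absolute constant.

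\subsubsection*{The linear terms}
Since $|g''|\le bkg'$, summation by parts gives
\[
\int(Kg)G^2\le\int g'\Big(2(\nabla G)^2+\big(\tfrac12b^2k^2+O(\eps)\big)G^2\Big).
\]
As $\frac12b^2<0.61$, the integral of $-sg'\tilde e+(Kg)G^2-3(\nabla g)(\nabla G)^2$ is at most $-J/3$.

\subsubsection*{The terms with $U$ and $U'\tilde N$}
These are at most $C\int e^{-|Z|}(\Omega+\Omega')w^2$. Since
\[
e^{-|Z|}(\Omega+\Omega')\le C\max(e^{-|Z|},e^{-R})\Omega',
\]
they are at most $\frac1{100}J+C\Lambda_0$.

\subsubsection*{The cubic term}
Apply \eqref{cell} with a small $\nu$. If $j\ge0$ and $m_j\le\theta_1$, the last term of \eqref{cell} is absorbed by $J$. If $j<0$, then $m_j\le C\gamma e^{|j|/10}$, and so $\Omega'(j)m_j^{2/3}\le C\gamma^{2/3}e^{-|j|}$. The total is at most $\frac1{100}J+C\gamma^{2/3}W+C\mathcal R$.

\subsubsection*{The modulation terms}
By the Cauchy--Schwarz inequality,
\[
|\dot Y-s|\int g|U'w|\le CJ^{1/2}\big(\Lambda_0^{1/2}+e^{-R_0/3}J^{1/2}\big).
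\]
The remaining terms are bounded by $|\dot Y-s|\int\Omega'w^2$, $|\dot k|\int|Z|\Omega'w^2$, and $C_R|\dot k|\Lambda^{1/2}$. Each of these is at most $C_R\gamma^{1/2}(J+W)$.

\medskip
Altogether, for $\gamma$ small in terms of $R$,
\begin{equation}\label{dissip}
\Omega(\infty)\frac{d\mathcal E}{dT}\le-\tfrac14J+C\Lambda_0+C_R\gamma^{1/2}W+C\mathcal R,
\end{equation}
where $C$ is independent of $R$.

\subsection{Removal of the local term}
We recall the theorem of Pego and Weinstein \cite{PW}; see also \cite[Section 2]{MT}. Let $\phi_k=k^2Q(k\,\cdot)$ and $0<a<k/\sqrt3$. The operator $\mathcal A=\partial_X(-\partial_X^2+k^2-6\phi_k)$ generates a $C_0$-semigroup on $L^2(e^{2aX}dX)$. Its generalized kernel is spanned by $\phi_k'$ and $\partial_k\phi_k$. The component of a function $z$ along $\partial_k\phi_k$ is a multiple of $\int\phi_kz$. On the spectral complement of the generalized kernel, the semigroup decays exponentially. We use this with $a=bk/2$.

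\begin{lemma}\label{observe}
Given $\nu>0$, there are $R\ge R_0$, $C$, and $\gamma$ such that
\[
\int_0^{T_1}\Lambda_0\le\nu\int_0^{T_1}J+C\mathcal P(0).
\]
\end{lemma}

\begin{proof}
Fix a large $S$. For $T\le T_1$, let $I=[T-S,T]\cap[0,\infty)$ and $I'=[T-1,T]\cap[0,\infty)$. By summing over $T=T_1,T_1-1,\dots$, we see that it suffices to prove
\begin{equation}\label{window}
\int_{I'}\Lambda_0\le\frac\nu{S+1}\int_IJ+C\mathcal P(0)1_{T<S}.
\end{equation}
Suppose that this fails along a sequence with $R,C\to\infty$ and $\gamma\to0$. Let $\lambda^2=\int_IJ$ and $z_n=\lambda^{-1}w(\cdot+Y)$. Since $\Lambda_0=O(\gamma)$, we have $\lambda\to0$. If $T<S$, then also $\mathcal P(0)=o(\lambda^2)$.

By \eqref{modul} and \eqref{ksmall}, $(\dot Y-s)/\lambda$ is bounded in $L^2(I)$ and $\dot k/\lambda\to0$ in $L^2(I)$. Use \eqref{relmass} with a test function of $X-Y$ and divide by $\lambda$. The quadratic term is $O(\lambda)$ in $L^1(I)$, so the moments of $z_n$ are equicontinuous. Together with the bound on $\nabla G/\lambda$, this gives compactness in $L^2(I;L^2_{loc})$. If $|I|\to0$, then the moments tend to zero uniformly, and so $\lambda^{-2}\int_I\Lambda_0\to0$.

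Otherwise, after a translation in time, a subsequence converges to a function $z$. It satisfies $\iint e^{bkX}z^2\le1$ and
\[
z_T=\mathcal Az+\alpha(T)\phi_k',\qquad\int\phi_kz=\int\beta z=0,
\]
where $k$ is constant and $\alpha\in L^2$. The projection of $z$ onto the spectral complement is a weak solution of the homogeneous equation, so it is given by the semigroup. The two constraints bound $z$ by this projection. If $T<S$, then $z$ vanishes initially and hence identically. If $T\ge S$, exponential decay gives $\lim\lambda^{-2}\int_{I'}\Lambda_0\le Ce^{-S/C}$. For large $S$, each case contradicts the failure of \eqref{window}.
\end{proof}

\subsection{Proof of Proposition \ref{repprop}}
Choose $\nu$ so that $C\nu\le\frac18$ for the constant in \eqref{dissip}. This fixes $R$. Integrating \eqref{dissip}, we obtain
\[
\mathcal E(T_1)+C^{-1}\int_0^{T_1}J\le\mathcal E(0)+C\gamma^{1/2}\int_0^{T_1}W+C\varrho.
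\]
This implies \eqref{junk}. Combining a large multiple of it with \eqref{push} gives \eqref{lyap}. \qed

\section{Proof of Theorem \ref{mainth}}\label{proofsec}

\subsection{Overview}
\begin{definition}\label{traindef}
A \emph{train of length $M$} for $u$ consists of $C^1$ functions $\eps_j(t)$ and $\xi_j(t)$, $1\le j\le M$, defined for large $t$, such that:
\begin{enumerate}[$(a)$]
\item $\dot\eps_j\in L^1$, and $\eps_j(t)$ has a positive limit with speed $c_j$. The function $\dot\xi_j-c(\eps_j(t))$ lies in $L^2$ and tends to $0$. Also $\xi_j-\xi_{j+1}\to\infty$.
\item The remainder $u-\sum_jU_{\eps_j(t)}(\cdot\,;\xi_j)$ tends to $0$ in $\ell^2(x>\xi_M-r)$ for every $r$.
\item The function $W_M(t)=\sum_xe^{-\eps_M(t)|x-\xi_M|}(u-U_{\eps_M(t)}(\cdot\,;\xi_M))^2\one$ lies in $L^1$.
\end{enumerate}
For the empty train we set $c_0=\infty$.
\end{definition}

\begin{proposition}\label{extend}
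There is a $\delta>0$ with the following property. Let $u$ satisfy Assumption \ref{solass} and have a train of length $M$. If the remainder does not tend to $0$ in $\ell^2(x>\sigma t)$ for some $\sigma\in(1,c_M)$, then the train extends to one of length $M+1$.
\end{proposition}

Theorem \ref{mainth} follows by extending the empty train for as long as the proposition applies. The limits of the $\eps_j(t)$ are ordered because $\xi_j-\xi_{j+1}\to\infty$. If some $c_M$ is smaller than $\sigma$, then \eqref{resolution} follows from $(b)$. Otherwise the process has stopped, and \eqref{resolution} holds by the proposition.

To prove the proposition, we select the largest scale at which the remainder keeps invading quiet regions. On that scale, Proposition \ref{kdvprop} produces an isolated solitary wave. By Proposition \ref{repprop}, this wave can lose its isolation only after a definite gain in $H-C_0\mathcal E$. The KdV flow then isolates a wave again, without loss. Since the scale is maximal, this can happen only finitely often.

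\subsection{Discarding the train}\label{discard}
Let $\mathcal H$ be the total energy of the limiting waves of the train. Let $E(x,t)$ be the energy to the right of $x+t$ at time $t$, minus $\mathcal H$. In a frame, we write $E(X,T)$ for the rescaled quantity and $Y_M$ for the position of the last wave.

Take $\ell$ large and then $t$ large. By $(b)$, the energy in $X>Y_M-\ell$ is $\mathcal H+o(1)$, and the energy in $Y_M-3\ell<X<Y_M-\ell$ is $o(1)$. In particular, the distance from the train to any point where $E(X,T)\ge1$ tends to infinity with $t$.

We call a frame \emph{late} if both $t_0$ and the distance from its origin forward to the train are large, in terms of $u$ and $\eps$. Consider a late frame and a bounded interval of $T$. The region $X>Y_M-\ell$ contributes $o(1)$ to every sum in Section \ref{lawsec} with an exponentially decaying weight. It contributes $\eps^{-3}\mathcal H+o(1)$ to $\int\chi_ae$. Hence the integrated estimates of Section \ref{lawsec} remain valid, up to additive errors $o(1)$, if $e$ is restricted to $X<Y_M-\ell$. We make this restriction from now on. Likewise, we subtract the energy of the train from $\mathcal E$.

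\begin{lemma}\label{transport}
Let $\chi=\chi_{1/4}$ and let $l_0(T)$ be a curve. Suppose that on $[T_0,T_1]$ the energy in the cell $[l_0+j,l_0+j+1)$ is at most $A$ for $j\ge0$ and at most $Be^{|j|/10}$ for $j<0$. Let $l$ be a line of slope $v\ge\frac18+CA^{2/3}$ such that $l-l_0\ge r+\frac14(T_1-T)$, where $r\ge0$. Then, in a late frame,
\[
\Big[\int\chi(X-l)e\Big]_{T_0}^{T_1}\le C_Be^{-r/4}+o(1).
\]
If $v$ is smaller than the limiting speed of $Y_M$, the error tends to $0$ as the initial time tends to infinity, uniformly in $T_1$ and in the position of $l$.
\end{lemma}

\begin{proof}
Integrate \eqref{mono}. The cells to the right of $l_0$ are absorbed by the term containing $\dot l$. The cells to the left of $l_0$ contribute at most $C_Be^{-(l-l_0)/4}$.

For the last assertion, suppose that $l\ge Y_M-2\ell$ at some time, and start the integration at the last such time. At that time $\int\chi(X-l)e=o(1)$, because $u$ is bounded. Afterwards, or throughout if there is no such time, $Y_M-l-2\ell$ is nonnegative and grows linearly. The total contribution of the train is therefore $O(e^{-\ell/4})$.
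\end{proof}

\subsection{Choice of the scale}
Let $\Theta$ be a large absolute constant, fixed by Lemmas \ref{scale} and \ref{start}. Let $\theta\le1$ be a sufficiently small absolute constant.

\begin{definition}
A point $(x,t)$ is \emph{$h$-quiet} if $E(x,t')\le h$ for all $t'\in[0,t]$. A scale $\eps\le4\sqrt\delta$ is \emph{active} if there are $\theta\eps^3$-quiet points $(x,t)$, with $t$ arbitrarily large, such that $E(x,t')>\Theta\eps^3$ for some $t'\in[t,t+24\eps^{-3}]$.
\end{definition}

In a frame of scale $\eps$, the level $h$ is measured in units of $\eps^3$.

\begin{lemma}\label{inactive}
Suppose that $4\eps$ is not active, and let $\tau=\frac1{256}$. There are constants $B_a$ and $L$, independent of $u$ and $\eps$, such that the following hold in late frames of scale $\eps$.
\begin{enumerate}[$(a)$]
\item If the origin is $64\theta$-quiet, then $E(0,T)\le64\Theta$ and $\int\chi_ae\le B_a$ for $|T|\le\tau$.
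\item If the origin is $16\theta$-quiet, then $E(L(T+\tau),T)\le64\theta$ on any given bounded interval of $T\ge0$. This holds for all $T\ge0$ if $L$ is smaller than the limiting speed of $Y_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $4\eps$ is not active, $E(0,T)\le64\Theta$ for $T\le\frac1{64}$. Lemma \ref{shadow} gives $(a)$.

We prove $(b)$ in steps of length $\tau$. Suppose that it holds on $[0,T_1-\tau]$. Then the point $(LT,(T-\tau)_+)$ is $64\theta$-quiet for $0\le T\le T_1$. By $(a)$, the curve $l_0=LT$ satisfies the hypothesis of Lemma \ref{transport}, with constants independent of $L$. Take
\[
l(T)=LT_1+\tfrac12L\tau-\tfrac12L(T_1-T).
\]
At time $T_1$ we obtain $\int\chi(X-l)e\le16\theta+Ce^{-L\tau/8}+o(1)$. This is at most $30\theta$ if $L$ is large. Since $\chi\ge\frac12$ to the right of $l$, $(b)$ holds at $T_1$.
\end{proof}

\begin{lemma}\label{scale}
Under the hypotheses of Proposition \ref{extend}, there is an active scale $\eps\le\sqrt\delta$ such that $4\eps$ is not active.
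\end{lemma}

\begin{proof}
If $\eps\ge\sqrt\delta$, every cell has bounded energy. Then \eqref{mono} shows that $\eps$ is not active, provided that $\Theta$ is large. It therefore suffices to find one active scale, since any active scale larger than half their supremum will do.

Suppose that there is none. The hypothesis on the remainder means that
\[
h:=\limsup_{t\to\infty}E((\sigma-1)t,t)>0.
\]
Choose $\eps$ so small that $64\theta\eps^3<h$ and $L\eps^2<24(\sigma-1)$. There is a late frame of scale $\eps$ with a $16\theta$-quiet origin. If $M=0$, take $x_0$ large. If $M>0$, put the origin a large fixed distance behind the train and take $t_0$ large; this point is quiet because $\dot\xi_M\to c_M>1$. Now Lemma \ref{inactive}$(b)$ gives $h\le64\theta\eps^3$, a contradiction.
\end{proof}

\subsection{Limits at the leading edge}
Suppose that Proposition \ref{extend} is false. Then there are solutions $u_n$, with $\delta_n\to0$, and trains which satisfy its hypotheses but do not extend. Let $\hat\eps_n$ be the scales from Lemma \ref{scale}. For each $n$ we only use frames so late that the errors $o(1)$ above tend to zero as $n\to\infty$.

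We call a sequence of such frames, defined along a subsequence of $n$, \emph{admissible} if it has scales $\hat\eps_n$ and $16\theta$-quiet origins. By Lemmas \ref{inactive} and \ref{limit}, we may assume that it has a limit $q\in\mathcal K$. We attach to it the two numbers
\[
\kappa=\kappa_*(q)\le\kappa_{\max},\qquad\mu=\lim_{r\to\infty}\limsup_{n\to\infty}E_n(r,0)\ge0.
\]
Thus $\mu$ is the energy which is lost to the right in the limit.

\begin{lemma}\label{start}
There is an admissible sequence with $\kappa>2$ and $\mu\le\theta$.
\end{lemma}

\begin{proof}
Since $\hat\eps_n$ is active, we can take $\theta$-quiet origins such that $E_n(0,T)>\Theta$ for some $T\in[0,1]$. Clearly $\mu\le\theta$. The constants in the rest of this proof are independent of $\theta$, $\Theta$, and $L$.

By Lemma \ref{shadow}, $\int\chi_ae_n\le C_a$ at $T=-1$. Suppose that $\kappa_*(q)\le2$, and let $y$ correspond to $\kappa=2$. At $T=-1$ we have $\int\chi_{1/12}y^2\le C$, by \eqref{ybound} and the contraction in the proof of Lemma \ref{lax}. In \eqref{gardner}, the quartic term controls the lower powers of $y$ up to a constant. Hence
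\[
\int_{-1}^1\!\int e^{-|X|/12}q^2\le C.
\]
By Lemma \ref{limit} and \eqref{third}, $E_n(0,T)\le C$ on $[0,1]$ for large $n$. This is a contradiction if $\Theta$ is large.
\end{proof}

\begin{lemma}\label{cycle}
There is an absolute constant $C_1$ such that, for each $\eta>0$, there is a $g_0>0$ with the following property. If an admissible sequence has $\kappa>\frac32$ and $\mu\le2\theta$, then there is another one whose numbers $\kappa',\mu'$ satisfy
\begin{equation}\label{gain}
\mu'\le\mu+\eta g,\qquad\kappa'^3-C_1\mu'\ge\kappa^3-C_1\mu+g/C_1
\end{equation}
for some $g\ge g_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: an isolated wave appears.}
Apply Proposition \ref{kdvprop}, choosing times $t_i$ at which $q_n\to q$ strongly in $L^2_{loc}(\R)$. Integrate \eqref{third} with $a=\frac14$ along the line $l_i$, and use \eqref{swept}. Letting $n\to\infty$ and then $i\to\infty$, we find
\[
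\sup_{0\le T\le t_i}\int\chi_{1/4}(X-l_i)e_n\le\mu+Ce^{-r/12}+o(1).
\]
In particular, the point $(x_i+r_0,t_i)$ is $16\theta$-quiet for a fixed large $r_0$. By a diagonal argument, we obtain new frames in which:
\begin{enumerate}[$-$]
\item $q_n(\cdot,0)\to Q_\kappa$ in $L^2_{loc}$;
\item the point $(r_0,0)$ is $16\theta$-quiet;
\item the energy lost to the right is at most $\mu$.
\end{enumerate}

\emph{Step 2: the wave is followed.}
Pass to the scale $2\kappa\hat\eps_n$, in which $Q_\kappa$ becomes $Q$, and use the notation of Section \ref{repsec}. Energies at this scale are converted to the scale $\hat\eps_n$ by the factor $8\kappa^3\ge1$. By Step 1 and Lemma \ref{inactive}$(a)$,
\[
k(0)\to1,\qquad\mathcal P(0)\to0,\qquad\limsup8\kappa^3\mathcal E(0)\le\mu.
\]
Take $\gamma$ small in terms of $\eta$, $\theta$, and $\kappa_{\max}$. Let $[0,T_1)$ be the maximal interval on which
\begin{equation}\label{boot}
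\mathcal P(T)+\int_0^T(J+W)<\gamma\qquad\text{and}\qquad8\kappa^3\mathcal E(T)<3\theta.
\end{equation}
By \eqref{modul}, $|k-1|\le C\gamma$ and $\dot Y\ge\frac34$ on this interval.

We claim that $\int_0^{T_1}\mathcal R\to0$. By \eqref{boot}, a cell with $j\ge0$ and $m_j>\theta_1$ must lie at the train. So $\mathcal R=0$ if $M=0$. If $M>0$, let $\eps(t)$ and $\xi(t)$ be the parameters of the new wave in the original variables. Put $d=\xi_M-\xi$ and $\Delta=\eps_M(t)-\eps(t)$. Then $\mathcal R\le C_ne^{-\eps d}$. Here $C_n$ depends on $u_n$ but not on how late the frame is. The infimum $d_0$ of $d$ is as large as we please, by Section \ref{discard}.

By Definition \ref{traindef}$(a)$, \eqref{modul}, and \eqref{boot}, we have
\[
\dot d=c(\eps_M)-c(\eps)+f,\qquad\int\big(f^2+|\dot\Delta|\big)dt\le C_n.
\]
Moreover, $\Delta(c(\eps_M)-c(\eps))\ge\Delta^2/C_n$. Let $a=\frac12\inf\eps(t)$. Integrating the derivative of $\Delta e^{-ad}$, we obtain
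\[
\int\Delta^2e^{-ad}dt\le C_ne^{-ad_0}.
\]
Considering separately the cases $|\Delta|d\le1$ and $|\Delta|d>1$, we also see that
\[
e^{-\eps d}\le3e^{-\eps_Md}+d^2\Delta^2e^{-\eps d}.
\]
The new wave contributes to $W_M$, so $e^{-\eps_Md}\le C_nW_M$. By Definition \ref{traindef}$(c)$, the integral of $e^{-\eps d}$ is therefore as small as we please in sufficiently late frames. This proves the claim.

Thus $\varrho\to0$ in Proposition \ref{repprop}. By \eqref{junk}, $8\kappa^3\mathcal E\le\frac52\theta$ on $[0,T_1)$ for large $n$. Only the first condition in \eqref{boot} can therefore end the interval.

\emph{Step 3: $T_1$ is finite.}
Suppose that $T_1=\infty$ for some large $n$. Then $J+W\in L^1$. By \eqref{localvar}, $w\to0$ locally around $Y$. Since $\mathcal P\le\gamma$, also $\Lambda\to0$. With \eqref{modul}, this shows that the new wave satisfies $(a)$ and $(c)$ of Definition \ref{traindef}.

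To check $(b)$, apply Lemma \ref{transport} on an interval $[T',T'']$. Take $l_0=Y+r_1$, where $r_1$ is so large that $A\le C\theta$. Take $l$ of slope $\frac12$ with $l(T'')=l_0(T'')+r$. As $T''\to\infty$ we have $l(T')\to\infty$, so the initial term tends to zero. Then let $T'\to\infty$. We obtain
\[
\limsup_{T\to\infty}E(Y+r_1+r,T)\le Ce^{-r/4}.
\]
Together with the local convergence, this proves $(b)$. So the train of $u_n$ extends, contrary to our assumption.

\emph{Step 4: the gain.}
The position $Y$ increases and $8\kappa^3\mathcal E<3\theta$. Hence the point at a fixed large distance ahead of $(Y(T_1),T_1)$ is $16\theta$-quiet at the scale $\hat\eps_n$. We take it as the origin of the new admissible sequence.

At time $T_1$ we have $\mathcal P+\mathcal D=\gamma$. Suppose that $\mathcal P(T_1)\ge\gamma/2$. Lemma \ref{inactive}$(a)$ with $a=\frac1{20}$ shows that a fixed bounded neighborhood of $Y$ carries at least half of $\mathcal P(T_1)$. Since $\mathcal P(0)\to0$, \eqref{localvar} then bounds $\mathcal D$ from below. In either case, along a subsequence,
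\[
g:=\lim8\kappa^3\mathcal D\ge g_0,
\]
where $g_0>0$ depends only on $\gamma$ and the fixed constants.

Let $\tilde\kappa=\kappa\lim k(T_1)>1$. At time $0$ the new limit is a translate of $Q_{\tilde\kappa}+w$, where $\int Q_{\tilde\kappa}w=0$ by \eqref{orth}. The ground state $f=\sech(\tilde\kappa X)$ of $-\partial_X^2-Q_{\tilde\kappa}$ has $f^2$ proportional to $Q_{\tilde\kappa}$. Hence $w$ does not contribute to \eqref{sturm} for this $f$. After cutting off $f$, we conclude that $\kappa'\ge\tilde\kappa$. Finally, $\mu'\le\lim8\kappa^3\mathcal E(T_1)$. Passing to the limit in \eqref{junk} and \eqref{lyap} gives \eqref{gain}.
\end{proof}

\subsection{Final steps}
We may assume that $C_1\theta\le1$. Choose $\eta$ so that $\eta C_1(\kappa_{\max}^3+1)\le\theta$. Start from the sequence of Lemma \ref{start} and apply Lemma \ref{cycle} repeatedly. After any number of steps, summation of \eqref{gain} gives
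\[
\kappa^3\ge7,\qquad\sum g\le C_1(\kappa_{\max}^3+1),\qquad\mu\le\theta+\eta\sum g\le2\theta.
\]
The first and third bounds show that the lemma can always be applied again. The second bound shows that it cannot, since each $g$ is at least $g_0$. This contradiction proves Proposition \ref{extend}, and with it Theorem \ref{mainth}. \qed

\section{The shock problem}\label{shocksec}

We now prove Theorem \ref{shockth}. Suppose that $|u|\le\delta$ for all time. Let $\sigma>1$ be as in Theorem \ref{mainth}$(iii)$. Then the energy in $x>\sigma t$ is bounded. It suffices to show that $\sigma\ge1+p_-/C$.

Use the frame of scale $\eps=1$ with origin $(0,0)$. The line $x=\sigma t$ becomes $X=vT$, where $v=24(\sigma-1)$. Apply \eqref{rho} on $[0,T_0]$ with
\[
g=\Big(1-\frac T{T_0}\Big)^2\sech\Big(\frac X{vT_0}-2\Big),
\]
and let $T_0\to\infty$. The region $X>vT_0$ has bounded energy and contributes $o(T_0)$. So does the term containing $Kg$.

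In $X\le vT_0$, the first three terms of \eqref{rho} control $g'e$, as in the proof of Lemma \ref{shadow}. Moreover,
\[
C^{-1}g'e-C|g_T||q|\ge-Cg_T^2/g',
\]
and the integral of $g_T^2/g'$ over this region is $O(v^2T_0)$. On the other hand, $\int g\rho$ vanishes at $T=T_0$ and is at least $p_-vT_0/C$ at $T=0$. Therefore
\[
0\ge C^{-1}p_-vT_0-Cv^2T_0-o(T_0).
\]
Hence $v\ge p_-/C$. \qed

\appendix
\section{Solitary waves}\label{app}

We prove Lemma \ref{wavelemma} by the fixed point method of \cite{FP}, keeping track of the exact rate of decay. Let $\mathsf A$ denote averaging over a centered interval of length one. Profiles $\mathsf r,\mathsf p$ define a traveling wave of speed $c$ if
\[
c^2\mathsf r=\mathsf A^2V'(\mathsf r),\qquad c\,\mathsf p=\mathsf AV'(\mathsf r).
\]
Let $S(z)=(\sin z/z)^2$, so that $c(\eps)^2=S(i\eps/2)$. With $\mathsf r=\eps^2\varphi(\eps\,\cdot)$, the first equation becomes $\varphi=m_\eps(-i\partial_X)n_\eps(\varphi)$, where
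\[
m_\eps(\zeta)=\frac{\eps^2}4\,\frac{S(\eps\zeta/2)}{S(i\eps/2)-S(\eps\zeta/2)},\qquad n_\eps(\varphi)=\frac4{\eps^4}\big(V'(\eps^2\varphi)-\eps^2\varphi\big)=\varphi^2+O(\eps^2\varphi^3).
\]
Near $0$, $S$ is an analytic function of $z^2$ with derivative $-\frac13$. Near the rest of the real axis, $|S|$ stays below $1$ and $zS'(z)$ is bounded. It follows that on $|\operatorname{Im}\zeta|\le\frac32$,
\[
m_\eps(\zeta)=\frac{a_\eps}{1+\zeta^2}+\tilde m_\eps(\zeta),
\]
where $\tilde m_\eps$ is analytic. The quantities $a_\eps-3$ and $\tilde m_\eps$, and their images under $\eps\partial_\eps$, are $O(\eps^2)$ uniformly on the strip.

Let $H_a$ be the space of even $f$ with $f\cosh aX\in H^3(\R)$. For $\eps=0$ the equation is $\varphi=3(1-\partial_X^2)^{-1}\varphi^2$, which is solved by $Q$. Its linearization on $H_{9/10}$ is a compact perturbation of the identity. It is injective because the kernel of $1-\partial_X^2-6Q$ is spanned by the odd function $Q'$. The implicit function theorem gives solutions $\varphi_\eps$ with $\varphi_\eps\to Q$ and $\eps\partial_\eps\varphi_\eps\to0$ in $H_{9/10}$.

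It follows that $n_\eps(\varphi_\eps)\to Q^2$ in $H_{3/2}$. The identity
\[
\varphi_\eps=\tfrac12a_\eps e^{-|X|}*n_\eps(\varphi_\eps)+\tilde m_\eps(-i\partial_X)n_\eps(\varphi_\eps)
\]
then gives the convergence with weight $e^{|X|}$ for $\varphi^1_\eps=\varphi_\eps$ and its derivative. The estimates for $\varphi^0_\eps$ follow from $c\,\mathsf p=\mathsf AV'(\mathsf r)$. \qed

\end{document}
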